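\documentclass[twoside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\SL}{{\rm SL}(n,\CC)}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\DeclareMathOperator{\dist}{dist}
\def\ge{\geqslant}
\def\le{\leqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Boundedness of solutions to AKNS systems]{A sharp condition for the boundedness of solutions to AKNS systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Muscalu, Tao, and Thiele asked whether the solutions of a general AKNS system with an $L^2$ potential are bounded for almost every value of the spectral parameter. We show that they need not be. In fact, for a generic $L^2$ potential, the truncated scattering matrices approximate every measurable $\SL$-valued function. We also prove that a decreasing majorant $v$ of the potential guarantees a.e.\ boundedness if and only if $\int_0^\infty v^2(x)\log(2+x)\,dx<\infty$. Finally, we find the optimal rate of growth of solutions and the exact order of the constant in the nonlinear Hausdorff--Young inequality for these systems.
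\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Denisov's ``daisy'' \cite{D1,D2} is a train of weak wave packets tuned to consecutive frequencies. It has a small $L^2$-norm, but the contributions of the packets to the argument of the transmission coefficient add up to a large logarithm. In \cite{D3}, a daisy was fitted into a single dyadic scale, which led to a sharp logarithmic condition for the existence of wave operators. In all these examples only a phase diverges, and the solutions stay bounded. Here we use the same mechanism to settle the boundedness problem for general AKNS systems.

Let $n\ge 2$ and let $D={\rm diag}(d_1,\ldots,d_n)$ have distinct real entries. Denote by $\cM$ the space of complex $n\times n$ matrices with zero diagonal. The AKNS system \cite{AKNS} with a locally integrable potential $V:\R^+\to\cM$ is
\begin{equation}\label{akns}
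u'=i\lambda Du+V(x)u,\qquad x\ge 0,\quad \lambda\in\R .
\end{equation}
Its solutions are $u(x)=e^{i\lambda Dx}Y(x,\lambda)u(0)$, where
\begin{equation}\label{Y}
Y'=WY,\qquad Y(0,\lambda)=\id,\qquad W(x,\lambda):=e^{-i\lambda Dx}V(x)e^{i\lambda Dx}.
\end{equation}
Since $W$ is traceless, $Y\in\SL$. The matrix $Y(x,\cdot)$ is the scattering matrix, or the nonlinear Fourier transform, of $V\chi_{[0,x]}$. The method of Christ and Kiselev gives the following result.

\begin{theorem}[Christ--Kiselev, \cite{CK1,CK2}]\label{tCK}
If $V\in L^p(\R^+,\cM)$ and $1\le p<2$, then all solutions of \eqref{akns} are bounded for a.e.\ $\lambda$.
\end{theorem}

The endpoint question comes from the work of Muscalu, Tao, and Thiele \cite{MTT3,MTT4}. It is recorded as an open problem in \cite{Mu}, see also \cite{MS}.\smallskip

\noindent{\bf Problem.} {\it Let $V\in L^2(\R^+,\cM)$. Are all solutions of \eqref{akns} bounded for a.e.\ $\lambda$?}\smallskip

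For triangular $V$ and $n=2$, the positive answer is Carleson's theorem. Triangular systems of larger size motivated the multilinear estimates in \cite{MTT3,MTT4,DMT}. It was shown in \cite{MTT2} that individual terms of the iteration series can be unbounded for $L^2$ potentials, but this does not decide the behavior of their sum. The special case $n=2$, $V_{21}=\overline{V_{12}}$ is known as the nonlinear Carleson problem, see \cite{MTT1,Po,BN} for results and discussion.

Our first theorem answers the Problem in the negative. It also shows that the $L^2$-norm of $V$ puts no restriction at all on the scattering matrix.

\begin{theorem}\label{t1}
{\rm (a)} For every measurable $G:\R\to\SL$ and all $\varepsilon,R>0$, there is $V:\R^+\to\cM$ supported in $[R,\infty)$ such that $\|V\|_2<\varepsilon$ and $Y(x,\cdot)\to G$ locally in measure as $x\to\infty$.

{\rm (b)} Every $V$ in a dense $G_\delta$ subset of $L^2(\R^+,\cM)$ has the following property: for each measurable $G:\R\to\SL$, there is a sequence $x_m\to\infty$ such that $Y(x_m,\lambda)\to G(\lambda)$ a.e. For such $V$ and a.e.\ $\lambda$, every nonzero solution of \eqref{akns} is unbounded.
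\end{theorem}

These statements are modeled on Menshov's theorems on representation by trigonometric series and on universal series \cite{Me}. In the linear theory, Plancherel's identity rules out universality for square-summable coefficients.

Next, we determine how much decay restores boundedness, and which linear constraints on $V$ could do so. We call a real-linear subspace $\cL\subset\cM$ {\it balanced} if, for every pair $j\ne k$, there is $(\alpha,\alpha')\in\R^2\setminus\{0\}$ such that
\[
\alpha X_{kj}=\alpha'\,\overline{X_{jk}}\qquad\text{for all } X\in\cL .
\]
The space $\cM$ is not balanced. Neither is its subspace of real matrices, nor its subspace of complex symmetric matrices.

\begin{theorem}\label{t2}
{\rm (a)} If $\int_0^\infty\|V(x)\|^2\log(2+x)\,dx<\infty$, then $\lim_{x\to\infty}Y(x,\lambda)$ exists for a.e.\ $\lambda$.

{\rm (b)} Suppose $\cL$ is not balanced and $v:\R^+\to(0,\infty)$ is a nonincreasing function with
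\begin{equation}\label{div}
\int_0^\infty v^2(x)\log(2+x)\,dx=\infty .
\end{equation}
Then there is $V\in L^2(\R^+,\cL)$ such that $\|V(x)\|\le v(x)$ for all $x$ and \eqref{akns} has an unbounded solution for every real $\lambda\ne0$.
\end{theorem}

For example, boundedness can fail for real potentials of size $O(x^{-1/2}/\log x)$. Part (a) is a version of a theorem of Lyons and Yang \cite{LY}, who proved that the same weight makes the partial sums of a Fourier series a geometric $2$-rough path. We include a short proof because we need its quantitative form.

When $n=2$, a balanced subspace either consists of triangular matrices or is conjugate, by a constant diagonal matrix, to a subspace of $\mathfrak{su}(1,1)$ or $\mathfrak{su}(2)$. So, the answer to the Problem is negative for every linear class of $2\times2$ potentials other than those of Carleson's theorem and of the $SU(1,1)$ and $SU(2)$ nonlinear Carleson problems. We make no claim about these two problems.

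The last theorem measures the failure of boundedness. For $U\in\SL$, put
\[
\ell(U):=\log\bigl(\|U\|_{\rm HS}^2/n\bigr)\ge0 .
\]
On $SU(1,1)$, this is comparable to the customary quantity $\log|U_{11}|$.

\begin{theorem}\label{t3}
{\rm (a)} If $V\in L^2(\R^+,\cM)$, then $\log\|Y(x,\lambda)\|=o(\log x)$ as $x\to\infty$ for a.e.\ $\lambda$.

{\rm (b)} For every positive function $\varepsilon(x)$ tending to zero at infinity, there are $V\in L^2(\R^+,\cM)$ and $x_m\to\infty$ such that, for each $\lambda\in\R$, we have $\|Y(x_m,\lambda)\|\ge x_m^{\varepsilon(x_m)}$ for all large $m$.

{\rm (c)} For $1\le p<2$, the best constant in the inequality
\begin{equation}\label{HY}
\bigl\|\sup\nolimits_{x}\ell(Y(x,\cdot))^{1/2}\bigr\|_{L^{p'}(\R)}\le C_p\|V\|_p
\end{equation}
satisfies $C_p\sim(2-p)^{-1/2}$. The same is true if $V$ is assumed to have compact support and the supremum is replaced by the value at $x=\infty$.
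\end{theorem}

For $SU(1,1)$, the question of whether the Hausdorff--Young constant stays bounded as $p\to2$ was raised in \cite{MTT1} and is the subject of \cite{Su}. By part (c), it does not stay bounded for general systems.\medskip

\noindent\textbf{Notation}
\begin{itemize}
\item $\R^+=[0,\infty)$, $\T$ is the unit circle, and $p'=p/(p-1)$. For a set $E$, $\chi_E$ is its indicator and $|E|$ is its Lebesgue measure.
\item $\id$ is the identity matrix and $E_{jk}$ are the matrix units. The symbols $\|\cdot\|$ and $\|\cdot\|_{\rm HS}$ denote the operator and Hilbert--Schmidt norms, and $\|V\|_p$ is the $L^p$-norm of $\|V(x)\|$.
\item We write $Y(x,\lambda,V)$ to indicate the potential, and $Y(\infty,\lambda,V)$ for the final value when $V$ has compact support. The transfer matrix from $s$ to $t$ is $Y_{s,t}:=Y(t,\lambda)Y(s,\lambda)^{-1}$.
\item $f\lesssim g$ and $f=O(g)$ mean $\|f\|\le Cg$, where $C$ may depend on $n$ and $D$. Further dependence is shown by subscripts or stated in the text. We write $f\sim g$ if $f\lesssim g\lesssim f$.
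\end{itemize}

\section{Proofs of Theorems \ref{t1}, \ref{t2}, and \ref{t3}}

We begin with the daisy that we need. Fix $j\ne k$ and use the variable $\xi:=(d_j-d_k)\lambda$. Take an interval $[a,b]$, real numbers $\mu<a$ and $\theta$, a small $\delta>0$, and a large $N$. Define
\begin{equation}\label{daisy}
Q(x):=\frac{\delta}{\sqrt N}\Bigl(e^{i\varphi(x)}E_{jk}-ie^{-i\varphi(x)}E_{kj}\Bigr)\chi_{[N(a-\mu),\,N(b-\mu)]}(x),
\end{equation}
where $\varphi(x):=x^2/(2N)+\mu x+\theta$. Then
\begin{equation}\label{cost}
\|Q\|_2^2=\delta^2(b-a).
\end{equation}

Informally, the pieces of $Q$ of length $\sqrt N$ are the petals. As in \cite{D3}, each has $L^1$-norm $\delta$ and occupies its own frequency window of width $N^{-1/2}$. A petal lying $m$ windows away from $\xi$ contributes about $\delta^2/m$ to the logarithm of the diagonal entries of $Y$. We have merged the petals into a chirp, the test function of \cite{MTT2}. The factor $-i$ in \eqref{daisy} makes the accumulated logarithm real, so that it changes the size of the solution instead of its phase.

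To make this precise, put
\[
t:=\frac{x-N(\xi-\mu)}{\sqrt N},\qquad \zeta:=e^{i\theta-iN(\xi-\mu)^2/2},
\]
so that $e^{i(\varphi(x)-\xi x)}=\zeta e^{it^2/2}$. On the support of $Q$, the variable $t$ runs from $t_-:=\sqrt N(a-\xi)$ to $t_+:=\sqrt N(b-\xi)$. After conjugation by the unitary matrix $\id+(\zeta-1)E_{jj}$, equation \eqref{Y} becomes the model equation \eqref{model} from the Appendix with
\[
A=E_{jk},\qquad B=-iE_{kj},\qquad K=i[A,B]=E_{jj}-E_{kk}.
\]
We apply Lemma \ref{LZ} in two situations.

First, let $t_-\le-1$ and $t_+\ge1$. Then
\begin{equation}\label{in}
Y(\infty,\lambda,Q)=(\id+O(\delta))\,T\,(\id+O(\delta)),
\end{equation}
where $T$ differs from $\id$ only in the entries
\begin{equation}\label{T}
\begin{pmatrix}T_{jj}&T_{jk}\\ T_{kj}&T_{kk}\end{pmatrix}
=\begin{pmatrix}
S_{jj}\,|t_+/t_-|^{\delta^2}&\zeta S_{jk}\,|t_+t_-|^{\delta^2}\\[2pt]
\bar\zeta S_{kj}\,|t_+t_-|^{-\delta^2}&S_{kk}\,|t_+/t_-|^{-\delta^2}
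\end{pmatrix}.
\end{equation}
The matrix $S$ depends only on $\delta$, and
\begin{equation}\label{S}
S=\id+O(\delta),\qquad S_{jk}=\sqrt{2\pi}\,e^{i\pi/4}\delta\,(1+o(1)),\qquad \delta\to0 .
\end{equation}
In particular, there is $\delta_0>0$ such that
\begin{equation}\label{big}
\|Y(\infty,\lambda,Q)\|\ge\delta\,\bigl(N(b-\xi)(\xi-a)\bigr)^{\delta^2},\qquad \delta\le\delta_0 .
\end{equation}

Second, let $\dist(\xi,[a,b])\ge\eta\ge N^{-1/2}$. Now $t$ does not change sign, $|t|\ge1$, and the matrix $S_\pm$ in \eqref{asym} cancels. We get
\begin{equation}\label{out}
Y(x,\lambda,Q)=(\id+O(\delta))\,|t/t_-|^{\delta^2K}(\id+O(\delta))
\end{equation}
on the support of $Q$, with $\bigl|\log|t/t_-|\bigr|\le\log(1+(b-a)/\eta)$.

By \eqref{T}, a daisy of tiny $L^2$-norm can produce an off-diagonal entry of any size. This entry carries the rapidly oscillating factor $\zeta$. The next lemma removes the oscillation by combining finitely many daisies.

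\begin{lemma}\label{reach}
Let $I$ be a compact interval, $G\in\SL$, and $\varepsilon,R>0$. There is a potential $V$ with compact support in $(R,\infty)$ such that $\|V\|_2<\varepsilon$ and
\begin{itemize}
\item[(i)] $\|Y(\infty,\lambda,V)-G\|<\varepsilon$ for all $\lambda\in I$ outside a set of measure less than $\varepsilon$;
\item[(ii)] $\|Y(x,\lambda,V)-\id\|<\varepsilon$ for all $x$ whenever $\dist(\lambda,I)\ge\varepsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
If the lemma holds for $G_1$ and $G_2$ with all $\varepsilon$ and $R$, then it holds for $G_2G_1$: place the second potential to the right of the first. Every element of $\SL$ is a product of elementary matrices, so we may assume that $G=\id+fE_{jk}$ with $j\ne k$ and $f\in\CC$. Let $[a,b]=(d_j-d_k)I$ and fix a small $\eta>0$.

Take a closed arc $\Gamma\subset\T$ of length $2\pi(1-\eta)$. By Runge's theorem, $f/z$ is a uniform limit of polynomials on $\Gamma$. Hence there is a polynomial
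\[
P(z)=\sum_{l=1}^Lc_lz^l\qquad\text{with}\qquad |P(z)-f|<\eta,\quad z\in\Gamma .
\]
Put $\mu:=a-L(b-a)$ and let $N$ be large. For each $l$ with $c_l\ne0$, let $Q_l$ be the daisy \eqref{daisy} with $N$ replaced by $lN$, with $\theta=\arg c_l-\pi/4$, and with $\delta=\delta_l$ defined by
\[
\sqrt{2\pi}\,\delta_l\,(lN)^{\delta_l^2}=|c_l| .
\]
The left-hand side increases in $\delta_l$ from $0$ to $\infty$. So, $\delta_l$ is well defined, and $\delta_l\to0$ as $N\to\infty$. Set $V:=\sum_lQ_l$. By the choice of $\mu$, the supports $[lN(a-\mu),lN(b-\mu)]$ are disjoint. They move to infinity with $N$, and $\|V\|_2\to0$ by \eqref{cost}.

Write $z_N(\xi):=e^{-iN(\xi-\mu)^2/2}$. From \eqref{in}--\eqref{S},
\[
Y(\infty,\lambda,Q_l)=\id+c_lz_N^l(\xi)E_{jk}+o(1),\qquad N\to\infty,
\]
uniformly in $\xi\in[a+\eta,b-\eta]$. Since $E_{jk}^2=0$, the product of these matrices is
\[
Y(\infty,\lambda,V)=\id+P(z_N(\xi))E_{jk}+o(1).
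\]
For each integer $l\ne0$, we have $\int_a^bz_N^l\,d\xi\to0$. Thus $z_N$ becomes uniformly distributed on $\T$, and the measure of $\{\xi\in[a,b]:z_N(\xi)\notin\Gamma\}$ tends to $\eta(b-a)$. Finally, \eqref{out} shows that $Y(x,\lambda,V)\to\id$ uniformly in $x$ and in $\xi$ with $\dist(\xi,[a,b])\ge\eta$. Choosing $\eta$ small and then $N$ large gives (i) and (ii).
\end{proof}

\noindent{\it Proof of Theorem \ref{t1}.} Local convergence in measure of $\SL$-valued functions is given by the metric
\[
\varrho(F,G):=\int_\R\min\bigl(1,\|F(\lambda)-G(\lambda)\|\bigr)e^{-|\lambda|}d\lambda .
\]
This metric space is separable. The $\SL$-valued step functions equal to $\id$ outside a bounded interval are dense in it.

(a) We construct compactly supported potentials $V_0=0,V_1,\ldots$, each extending the previous one to the right. Suppose $V_m$ has been chosen. The function $F_m:=Y(\infty,\cdot,V_m)$ is bounded on $\R$. Approximating $GF_m^{-1}$, we find a step function $H$ with $\varrho(HF_m,G)<2^{-m}$. We may assume that $H$ is constant on intervals $I_1,\ldots,I_L$ of length less than $2^{-m}$ with disjoint interiors, and that $H=\id$ elsewhere.

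Apply Lemma \ref{reach} to each interval $I_l$ and the value of $H$ on it, with a common accuracy $\varepsilon'$. Place each new potential to the right of $R$ and of everything constructed before. Let $V_{m+1}$ be the sum of $V_m$ and these $L$ potentials. For small $\varepsilon'$,
\[
\|V_{m+1}-V_m\|_2<2^{-m-1}\varepsilon,\qquad \varrho(F_{m+1},G)<2^{-m}.
\]
Now let $x$ lie between the right ends of the $(l-1)$-th and the $l$-th new potentials, counting $V_m$ as the zeroth one. Outside a set of $\lambda$ of measure $O(L\varepsilon')$, we have
\[
Y(x,\lambda,V_{m+1})=
\begin{cases}
H(\lambda)F_m(\lambda)+o(1),&\lambda\in I_1\cup\ldots\cup I_{l-1},\\
F_m(\lambda)+o(1),&\lambda\notin I_1\cup\ldots\cup I_l,
\end{cases}
\]
as $\varepsilon'\to0$, uniformly in $x$ and $\lambda$. Therefore, if $\varepsilon'$ is small enough,
\[
\varrho(Y(x,\cdot,V_{m+1}),G)\le\varrho(HF_m,G)+\varrho(F_m,G)+|I_l|+2^{-m}\lesssim2^{-m}.
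\]
The potential $V:=\lim V_m$ has the required properties.

(b) Let $\{G_l\}$ be a $\varrho$-dense sequence and put
\[
\mathcal O_{l,m}:=\bigl\{V\in L^2(\R^+,\cM):\ \varrho(Y(x,\cdot,V),G_l)<1/m\ \text{ for some }x>m\bigr\}.
\]
For fixed $x$, the matrix $Y(x,\lambda,V)$ is continuous in $V\in L^2$ uniformly in $\lambda$, so $\mathcal O_{l,m}$ is open. To see that it is dense, take any $V_0\in L^2$ supported in some interval $[0,R]$. Part (a), applied to $G=G_l\,Y(\infty,\cdot,V_0)^{-1}$, gives an arbitrarily small $V$ with $V_0+V\in\mathcal O_{l,m}$.

By Baire's theorem, $\bigcap_{l,m}\mathcal O_{l,m}$ is a dense $G_\delta$ set. For $V$ in this set and any $G$, we have $\varrho(Y(x_m,\cdot),G)\to0$ for some $x_m\to\infty$, and a subsequence converges a.e. Letting $G$ run over a countable dense set of constant matrices, we see that $\{Y(x,\lambda):x\ge0\}$ is dense in $\SL$ for a.e.\ $\lambda$. For such $\lambda$, the function $|u(x)|=|Y(x,\lambda)u(0)|$ is unbounded whenever $u(0)\ne0$. \qed\medskip

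\noindent{\it Proof of Theorem \ref{t2}.} (a) For an interval $J\subset\R^+$, let
\[
M_J(\lambda):=\sup_{s,t\in J}\Bigl\|\int_s^tW(x,\lambda)\,dx\Bigr\| .
\]
By the Carleson--Hunt theorem \cite{Ca,Hu}, the map $f\mapsto\sup_{s,t}|\int_s^tf(x)e^{-i\lambda x}dx|$ is bounded on $L^2(\R)$. It is trivially bounded from $L^1$ to $L^\infty$. Linearizing, interpolating, and applying the result to each entry of $W$, we get
\begin{equation}\label{CH}
\|M_J\|_{L^{p'}(\R)}\lesssim\|V\chi_J\|_p\qquad\text{uniformly in }p\in[1,2].
\end{equation}

We use Lemma \ref{tree} from the Appendix with the following tree. Split $\R^+$ at $1$, split each ray $[2^m,\infty)$, $m\ge0$, at $2^{m+1}$, and bisect all bounded intervals. A point $x$ belongs to $O(\log(2+x))$ intervals of length at least one, and we apply \eqref{CH} with $p=2$ to these. For the shorter intervals we use $M_J^2\le|J|\,\|V\chi_J\|_2^2$, which sums to at most $\|V\|_2^2$. So, the measure $\omega_\lambda$ from Lemma \ref{tree} satisfies
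\begin{equation}\label{wt}
\int_\Lambda\sup_x\ell(Y(x,\lambda))\,d\lambda\lesssim\int_\Lambda\omega_\lambda(\R^+)\,d\lambda\lesssim_\Lambda\int_0^\infty\|V(x)\|^2\log(2+x)\,dx
\end{equation}
for every bounded interval $\Lambda$. Hence $\omega_\lambda$ is finite for a.e.\ $\lambda$. For these $\lambda$, the matrix $Y$ is bounded, and \eqref{small} gives $Y_{s,t}\to\id$ as $t>s\to\infty$. Thus $Y(x,\lambda)$ converges.\smallskip

(b) {\it Step 1: algebra.} We claim that there are $X,X'\in\cL$ and $j\ne k$ with
\begin{equation}\label{nonreal}
(X_{jk}-iX'_{jk})(X_{kj}+iX'_{kj})\notin\R .
\end{equation}
Indeed, fix $j\ne k$ and write $q,r,q',r'$ for $X_{jk},X_{kj},X'_{jk},X'_{kj}$. Suppose the product in \eqref{nonreal} is real for all $X,X'\in\cL$. Taking $X'=0$ gives $qr\in\R$, and polarization gives ${\rm Im}\,(qr'+q'r)=0$. Expanding the product then gives ${\rm Re}\,(qr'-q'r)=0$. So, $qr'=\overline{q'r}$. Either $q=0$ throughout $\cL$, or we fix $X$ with $q\ne0$ and obtain $r'=c\,\overline{q'}$ for all $X'$, with the real constant $c=\overline{qr}/|q|^2$. If this happened for all pairs $j\ne k$, the space $\cL$ would be balanced.

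Fix $X,X',j,k$ as in \eqref{nonreal}, with $\|X\|+\|X'\|\le1$, and put $g:=d_j-d_k$. Let $A$ be obtained from $(X-iX')/2$ by keeping only the entries $(l,l')$ with $d_l-d_{l'}=g$. Let $B$ be obtained from $(X+iX')/2$ by keeping only those with $d_l-d_{l'}=-g$. The matrices $AB$ and $BA$ are diagonal because the $d_l$ are distinct.

Define a function $h$ on $\R$ by $h(d_l):=(AB)_{ll}$ and $h:=0$ elsewhere. Then $(BA)_{ll}=h(d_l+g)$, so $K:=i[A,B]$ has the diagonal entries
\[
K_{ll}=i\bigl(h(d_l)-h(d_l+g)\bigr).
\]
By \eqref{nonreal}, $h(d_j)\notin\R$. Let $d_l$ be the last point of the progression $d_j,d_j+g,\ldots$ at which $h$ is not real. Then ${\rm Re}\,K_{ll}\ne0$. Since $K$ is traceless,
\[
\kappa:=\max_l{\rm Re}\,K_{ll}>0 .
\]

{\it Step 2: covering an interval by narrow daisies.} Fix a compact interval $\Lambda\subset\R\setminus\{0\}$ and a number $\beta>1$. In Steps 2 and 3, constants may depend on $\Lambda$ and $\beta$. Choose $\sigma\in(0,1)$ so that
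\begin{equation}\label{gap}
|\lambda|\,|g-(d_l-d_{l'})|\ge2\sigma\qquad\text{for }\lambda\in\Lambda\text{ and }d_l-d_{l'}\ne g,
\end{equation}
and put
\[
\sigma_m:=\min\bigl(\sigma,\ \beta^{-1}m2^mv^2(2^{m+1})\bigr),\qquad m\in\N .
\]
By \eqref{div} and the monotonicity of $v$, the series $\sum\sigma_m$ diverges. It still diverges after we discard the indices with $\sigma_m<m^{-2}$. So, given a large $m_0$, we can cover $g\Lambda$ by finitely many adjacent intervals $[a_m,a_m+\sigma_m]$ with distinct remaining indices $m\ge m_0$ and with total length at most $|g\Lambda|+1$. For these $m$, let
\[
\delta_m^2:=\frac\beta m,\qquad N_m:=\frac{2^m}{\sigma_m},\qquad \rho_m:=\frac{\delta_m}{\sqrt{N_m}},\qquad\varphi_m(x):=a_mx+\frac{(x-2^m)^2}{2N_m},
\]
and define
\[
Q_{\Lambda,\beta}:=\sum_m\rho_m\,(X\cos\varphi_m+X'\sin\varphi_m)\,\chi_{[2^m,2^{m+1})} .
\]
This potential takes values in $\cL$. Since $\rho_m^2=\beta\sigma_m/(m2^m)\le v^2(2^{m+1})$, we have
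\begin{equation}\label{size}
\|Q_{\Lambda,\beta}(x)\|\le v(x),\qquad \|Q_{\Lambda,\beta}\|_2^2\le\sum_m\frac{\beta\sigma_m}{m}\lesssim\frac1{m_0}.
\end{equation}

{\it Step 3: a large transfer matrix.} Let $\lambda\in\Lambda$. Choose $m$ and $x_0\in J:=[2^m,2^{m+1}]$ with $\varphi_m'(x_0)=g\lambda$. On $J$, split the matrix $W$ that corresponds to $Q_{\Lambda,\beta}$ as $W_0+W_1$, where
\[
W_0:=\rho_m\bigl(e^{i(\varphi_m-g\lambda x)}A+e^{-i(\varphi_m-g\lambda x)}B\bigr).
\]
In the variable $t=(x-x_0)/\sqrt{N_m}$, the equation $Z'=W_0Z$ is \eqref{model} with $\delta=\delta_m$. The matrices $A$ and $B$ get multiplied by conjugate unimodular constants, which does not change $K$. The variable $t$ runs over an interval that contains $0$ and has length
\[
T_m=(2^m\sigma_m)^{1/2}\in[2^{m/2}/m,\ 2^{m/2}].
\]
Since $\delta_m^2\log T_m\le\beta$, Lemma \ref{LZ} shows that all transfer matrices $Z_{x,x'}$ of this equation, $x,x'\in J$, are $O(1)$. At one of the endpoints $x_1$ of $J$ we have $|t|\ge T_m/2$. For large $m_0$, the same lemma gives
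\[
\|Z_{x_0,x_1}\|\ge\tfrac12(T_m/2)^{\kappa\delta_m^2}\ge\tfrac12e^{\kappa\beta/4}.
\]

The matrix $W_1$ is a finite sum of terms $\rho_me^{i\psi(x)}C$ with bounded constant matrices $C$. Each $\psi'$ is monotone, and $|\psi'|\ge\sigma$ by \eqref{gap}. Integration by parts yields $F(x):=\int_{x_0}^xW_1=O(\rho_m)$. Substituting $Y_{x_0,x}=(\id+F(x))\widetilde Y(x)$, we get $\widetilde Y(x_0)=\id$ and
\[
\widetilde Y'=(\id+F)^{-1}(W_0+WF)\widetilde Y=\bigl(W_0+O(\rho_m^2)\bigr)\widetilde Y .
\]
Because $\rho_m^2|J|\le\beta/m$, Duhamel's formula and Gronwall's inequality imply $\widetilde Y(x)=Z_{x_0,x}+O(1/m)$. Thus, for large $m_0$ and every $\lambda\in\Lambda$,
\begin{equation}\label{large}
\|Y_{x_0,x_1}\|\ge\tfrac14e^{\kappa\beta/4}.
\end{equation}

{\it Step 4: conclusion.} Take compact intervals $\Lambda_l\subset\R\setminus\{0\}$ that cover every nonzero point infinitely often, and let $\beta_l\to\infty$. Put $V:=\sum_lQ_{\Lambda_l,\beta_l}$. At each stage, choose $m_0$ so large that \eqref{large} holds, the new term lies to the right of the previous ones, and its $L^2$-norm is less than $2^{-l}$. By \eqref{size}, $V\in L^2(\R^+,\cL)$ and $\|V(x)\|\le v(x)$. If $Y(\cdot,\lambda)$ were bounded for some $\lambda\ne0$, then its inverse would be bounded too, since $\det Y=1$. This contradicts \eqref{large}. \qed\medskip

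\noindent{\it Proof of Theorem \ref{t3}.} (a) Let $R_m:=2^{2^m}$ and apply \eqref{wt} to $V\chi_{[0,R_m]}$. Since $\sum_{m:R_m\ge x}2^{-m}\lesssim1/\log(2+x)$, we obtain
\[
\int_\Lambda\sum_{m\ge1}2^{-m}\sup_{x\le R_m}\ell(Y(x,\lambda))\,d\lambda\lesssim_\Lambda\|V\|_2^2 .
\]
So, $\sup_{x\le R_m}\ell(Y(x,\lambda))=o(2^m)$ for a.e.\ $\lambda$. It remains to note that $2\log\|Y\|\le\ell(Y)+\log n$ and that $\log x\sim2^m$ on $[R_{m-1},R_m]$.

(b) Let $Q_m$ be the daisy \eqref{daisy} with $[a,b]=[-m,m]$, $\mu=-m-1$, $\delta=\delta_m:=2^{-m}\delta_0$, and $N=N_m$. Its support is $[N_m,x_m]$, where $x_m:=(2m+1)N_m$. We choose $N_m>x_{m-1}$ recursively, starting from $x_0:=0$, and put $V:=\sum_mQ_m$. By \eqref{cost}, $V\in L^2$ for any such choice. For $|\xi|\le m-1$, the bound \eqref{big} gives
\[
\|Y(x_m,\lambda)\|\ge\frac{\|Y(\infty,\lambda,Q_m)\|}{\|Y(x_{m-1},\lambda)^{-1}\|}\ge\delta_mN_m^{\delta_m^2}\exp\Bigl(-\sum_{l<m}\|Q_l\|_1\Bigr).
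\]
The right-hand side exceeds $x_m^{\varepsilon(x_m)}$ once $N_m$ is large enough.

(c) Let $\|V\|_p=1$. We use Lemma \ref{tree} with the tree in which every interval is split into two parts of equal measure $(\|V(x)\|^p+e^{-x})dx$. An interval $J$ of generation $m$ satisfies $\|V\chi_J\|_p^p\le2^{1-m}$. By Minkowski's inequality in $L^{p'/2}$ and \eqref{CH},
\[
\bigl\|\sup\nolimits_x\ell(Y(x,\cdot))\bigr\|_{L^{p'/2}}\lesssim\sum_J\|M_J\|_{L^{p'}}^2\lesssim\sum_{m\ge0}2^{m(1-2/p)}\lesssim\frac1{2-p}.
\]

For the lower bound, take the daisy \eqref{daisy} with $[a,b]=[0,3]$, $\delta=\delta_0$, and $N=\exp(L/(2-p))$, where $L$ is a large constant. Then
\[
\|Q\|_p=3^{1/p}\delta_0N^{(2-p)/(2p)}\le3\delta_0e^{L/2}.
\]
For $\xi\in[1,2]$, the estimate \eqref{big} gives
\[
\ell(Y(\infty,\lambda,Q))\ge\frac{2\delta_0^2L}{2-p}+2\log\delta_0-\log n\ge\frac1{2-p},
\]
provided that $L$ is large in terms of $\delta_0$ and $n$. This proves both assertions. \qed

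\section{Appendix}

The first lemma concerns the Landau--Zener equation \cite{Ze} with general matrix coefficients:
\begin{equation}\label{model}
Z'(t)=\delta\bigl(e^{it^2/2}A+e^{-it^2/2}B\bigr)Z(t),\qquad Z(0)=\id .
\end{equation}
In the off-diagonal $2\times2$ case, it can be solved in parabolic cylinder functions and the asymptotics below is classical. We give a direct proof.

\begin{lemma}\label{LZ}
Let $\|A\|,\|B\|\le1$ and $K:=i[A,B]$. For all $\delta>0$ smaller than an absolute constant, there are matrices $S_\pm=\id+O(\delta)$ such that
\begin{equation}\label{asym}
Z(t)=\bigl(\id+O(\delta|t|^{-1/2})\bigr)\,|t|^{\delta^2K}S_\pm,\qquad\pm t\ge1,
\end{equation}
and $Z(t)=\id+O(\delta)$ for $|t|\le1$. The constants in these bounds are absolute. For fixed $A$ and $B$,
\begin{equation}\label{born}
S:=S_+S_-^{-1}=\id+\sqrt{2\pi}\,\delta\,\bigl(e^{i\pi/4}A+e^{-i\pi/4}B\bigr)+o(\delta),\qquad\delta\to0 .
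\end{equation}
\end{lemma}

\begin{proof}
The bound for $|t|\le1$ is immediate. Denote the coefficient in \eqref{model} by $\Omega(t)$. For $|t|\ge1$, put
\[
P_1:=\frac{\delta}{it}\bigl(e^{it^2/2}A-e^{-it^2/2}B\bigr),\qquad P_2:=-\frac{\delta^2}{2t^2}\bigl(e^{it^2}A^2+e^{-it^2}B^2\bigr).
\]
Direct computation gives
\[
P_1'=\Omega-\frac{P_1}{t},\qquad P_2'=\Omega P_1-\frac{\delta^2K}{t}-\frac{2P_2}{t}.
\]
Hence $Z_1:=(\id+P_1+P_2)^{-1}Z$ solves
\[
Z_1'=\bigl(\delta^2K/t+O(\delta t^{-2})\bigr)Z_1 .
\]
Assume that $\delta^2\|K\|\le1/8$, so that $\|\,|t|^{\pm\delta^2K}\|\le|t|^{1/8}$. Then $Z_2:=|t|^{-\delta^2K}Z_1$ satisfies
\[
Z_2'=O(\delta|t|^{-7/4})Z_2,\qquad Z_2(\pm1)=\id+O(\delta).
\]
Therefore, the limits $S_\pm:=Z_2(\pm\infty)=\id+O(\delta)$ exist, and $Z_2(t)=(\id+O(\delta|t|^{-3/4}))S_\pm$. Moving this error to the left of $|t|^{\delta^2K}$ costs a factor $|t|^{1/4}$, which proves \eqref{asym}.

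Now fix $t$ with $\pm t\ge1$. By \eqref{asym} and one iteration of \eqref{model},
\[
\frac{S_\pm-\id}{\delta}=\int_0^t\bigl(e^{is^2/2}A+e^{-is^2/2}B\bigr)ds+O(|t|^{-1/2})+O_t(\delta).
\]
Let $\delta\to0$ and then $t\to\pm\infty$. The Fresnel integral $\int_\R e^{is^2/2}ds=\sqrt{2\pi}e^{i\pi/4}$ gives \eqref{born}.
\end{proof}

The second lemma supplies all our upper bounds. Its proof follows the ideas of \cite{CK2,Ly,LY}. By a {\it tree} we mean a family of intervals obtained from $\R^+$ by splitting it, and then each resulting interval $J$, at an interior point $c_J$ into a left part $J^-$ and a right part $J^+$. We require the points $c_J$ to be dense in $\R^+$.

\begin{lemma}\label{tree}
Let $W$ be a locally integrable traceless $n\times n$ matrix function, and let $Y_{s,t}$ be the transfer matrices of $Y'=WY$. Given a tree, put $M_J:=\sup_{s,t\in J}\|\int_s^tW\|$. Let $\omega$ be the measure that has mass $M_J^2$ at each point $c_J$, and write $\omega(s,t)$ for the measure of the open interval $(s,t)$. Then, for $0\le s<t<\infty$,
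\begin{equation}\label{small}
\|Y_{s,t}-\id\|\le16\,\omega(s,t)^{1/2}\qquad\text{if }\ \omega(s,t)\le2^{-8},
\end{equation}
and $\ell(Y_{s,t})\lesssim\omega(s,t)$ in all cases.
\end{lemma}

\begin{proof}
We may assume that $\omega(s,t)<\infty$. Write $Y_{s,t}=\id+\sum_{r\ge1}I_r(s,t)$, where
\[
I_r(s,t):=\int_{s<x_1<\ldots<x_r<t}W(x_r)\cdots W(x_1)\,dx_1\ldots dx_r .
\]
The interval $J$ of the earliest generation with $c_J\in(s,t)$ contains $(s,t)$. So, $\|I_1(s,t)\|\le M_J\le\omega(s,t)^{1/2}$. For a.e.\ pair $x_1<x_2$, there is exactly one $J$ with $x_1\in J^-$ and $x_2\in J^+$. Hence
\[
I_2(s,t)=\sum_{J:\,c_J\in(s,t)}\Bigl(\int_{J^+\cap(s,t)}W\Bigr)\Bigl(\int_{J^-\cap(s,t)}W\Bigr),\qquad\|I_2(s,t)\|\le\omega(s,t).
\]
We prove by induction that
\begin{equation}\label{Ir}
\|I_r(s,t)\|\le\gamma_r\,\omega(s,t)^{r/2},\qquad\text{where}\quad \gamma_1=1,\quad \gamma_r=2\sum_{l=1}^{r-1}\gamma_l\gamma_{r-l}.
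\end{equation}

Let $r\ge3$ and $\epsilon>0$. Put $\widetilde\omega:=\omega+\epsilon\,dx$ and $w:=\widetilde\omega(s,t)$. Split $(s,t)$ at a median $c$ of $\widetilde\omega$, so that each of the two open parts has measure at most $w/2$. We have
\[
I_r(s,t)=I_r(s,c)+I_r(c,t)+\sum_{l=1}^{r-1}I_l(c,t)I_{r-l}(s,c).
\]
Repeat this for both parts, and so on. After $m$ steps, there are $2^m$ intervals of $\widetilde\omega$-measure at most $2^{-m}w$. Their lengths tend to zero uniformly. Since $\|I_r\|\le(\int\|W\|)^r$ on each of them, the sum of $\|I_r\|$ over these intervals tends to zero. Only the cross terms remain, and the induction hypothesis gives
\[
\|I_r(s,t)\|\le\sum_{m\ge0}2^m(2^{-m-1}w)^{r/2}\sum_{l=1}^{r-1}\gamma_l\gamma_{r-l}=\frac{\gamma_rw^{r/2}}{2(2^{r/2}-2)}\le\gamma_rw^{r/2}.
\]
Sending $\epsilon\to0$ proves \eqref{Ir}. The numbers $2^{1-r}\gamma_r$ are the Catalan numbers, so $\gamma_r\le8^r$ and \eqref{small} follows.

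Suppose $\omega(s,t)\le2^{-8}$, and let $e^{\tau_1},\ldots,e^{\tau_n}$ be the singular values of $Y_{s,t}$. Then $\sum\tau_l=0$ and $\max\tau_l\le16\,\omega(s,t)^{1/2}$. It follows that $n^{-1}\sum e^{2\tau_l}=1+O(\omega(s,t))$, which is the required bound on $\ell$.

If $\omega(s,t)>2^{-8}$, repeated splitting at medians of $\omega$ cuts $(s,t)$ into at most $2^9\omega(s,t)$ open intervals of measure at most $2^{-8}$. By \eqref{small}, the transfer matrix across each has norm at most $2$. Thus $\ell(Y_{s,t})\le2\log\|Y_{s,t}\|\lesssim\omega(s,t)$.
\end{proof}

\bigskip
\noindent{\bf AI usage.} This note, including its proofs, was written by an AI system.

\end{document}
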